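\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fS}{\mathfrak S}
\newcommand{\MH}{\mathfrak M_H(G)}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\ve}{\varepsilon}
\newcommand{\cyc}{\mathrm{cyc}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}

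\begin{document}

\title{A counterexample to the $\MH$-conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $E/\Q$ be an elliptic curve with good ordinary reduction at a prime $p\ge5$, and let $G=\Gal(\Q(E[p^\infty])/\Q)$. Coates, Fukaya, Kato, Sujatha and Venjakob conjectured that the dual Selmer group of $E$ over $\Q(E[p^\infty])$ belongs to a certain category $\MH$ of modules over the completed group algebra of $G$. The formulation of their main conjecture depends on this. We give an explicit counterexample with $p=5$. We also show that the corresponding conjecture over number fields fails for every odd prime $p$.
\end{abstract}

\section*{Introduction}
{\renewcommand{\thefootnote}{}%
\footnotetext{{\it 2020 Mathematics Subject Classification:} 11R23, 11G05, 16S34}%
\footnotetext{{\it Keywords:} completed group algebras, Selmer groups, $\MH$-conjecture, $\mu$-invariants}}

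Let $p$ be an odd prime and let $G$ be a compact $p$-adic Lie group with a closed normal subgroup $H$ such that $G/H\simeq\Z_p$. We write $\La(G)=\Z_p[[G]]$. If $H$ is finite, then $\La(G)$ is an order over a power series ring, and its torsion modules can be studied by means of reduced norms and maximal orders. This is the setting of Nickel's conductor formula and of its applications to Fitting invariants \cite{Ni}. To deal with infinite $H$, Coates, Fukaya, Kato, Sujatha and Venjakob \cite{CFKSV} introduced the category $\MH$ of finitely generated $\La(G)$-modules $X$ such that
\begin{equation}\label{eqn:MH}
 X/X(p)\ \text{ is finitely generated over }\La(H).
\end{equation}
Here $X(p)$ is the $\Z_p$-torsion submodule of $X$. For finite $H$ these are simply the torsion modules. If $G$ has no element of order $p$, every module in $\MH$ has a characteristic element, and this element can be specialized to the one-dimensional quotients of $G$. So (\ref{eqn:MH}) is the condition that connects the general theory with the theory in dimension one; compare the discussion in \cite[\S1]{JN}.

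Now let $E/\Q$ be an elliptic curve without complex multiplication that has good ordinary reduction at $p\ge5$. Put $F_\infty=\Q(E[p^\infty])$, $G=\Gal(F_\infty/\Q)$ and $H=\Gal(F_\infty/\Q^\cyc)$, where $\cyc$ denotes the cyclotomic $\Z_p$-extension. Let $X(E/F_\infty)$ be the Pontryagin dual of the $p^\infty$-Selmer group. The \emph{$\MH$-conjecture} \cite[Conjecture 5.1]{CFKSV} asserts that $X(E/F_\infty)$ belongs to $\MH$. Coates and Sujatha \cite{CS} considered the same assertion over an arbitrary number field and for more general $p$-adic Lie extensions containing the cyclotomic one. By Nakayama's lemma it holds if $F_\infty$ is a pro-$p$-extension of a number field $F$ for which $X(E/F^\cyc)$ is finitely generated over $\Z_p$, and it is invariant under isogeny. Criteria for $\Z_p^2$-extensions are given in \cite{KMS}, and an analogue over function fields is proved in \cite{DKLL}.

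We show that the conjecture is false in its original form. Take $p=5$ and
\begin{equation}\label{eqn:curve}
 E:\quad y^2+y=x^3-1915493326\,x-32005338964690 .
\end{equation}
This curve has conductor $7\cdot29^2\cdot7079$. Our main result, Theorem \ref{thm:main}, says that $X(E/F_\infty)$ has a direct summand which is a torsion $\La(G)$-module, has no $\Z_5$-torsion, and is not finitely generated over $\La(H)$. The proof is unconditional. It uses only a small amount of arithmetic in fields of degree at most $4$, which we carry out in the text.

The reason for the failure is as follows. Over the real quadratic field $K=\Q(\sqrt{29})$ the module $E[5]$ is the sum of two lines, and each line is the kernel of reduction at one of the two primes above $5$. The Selmer group modulo $5$ is therefore built from cohomology classes with one-dimensional coefficients that are trivial at one of these primes and arbitrary at the other. Over the cyclotomic tower, totally odd coefficients have more global classes than local conditions, and totally even coefficients have fewer. The odd coefficients thus force the Selmer group to be large. The use of such counts to produce positive cyclotomic $\mu$-invariants goes back to Greenberg \cite{Gr} and Drinen \cite{Dr}. Our point is that complex conjugation is not central in $G$, so that the even and odd parts no longer separate over $F_\infty$. We prove that the excess in one part then cancels the deficit in the other. The link between the two parts is an inertia group at $7079$, and we detect it by comparing leading terms for a weighted filtration of the completed group algebra. Leading terms of tame relations are used in a similar spirit by Labute \cite{La}; see also the Bockstein maps of \cite{LLSWW}.

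In section 1 we reduce the problem to the vanishing of a compact Selmer group. Section 2 contains the arithmetic of the curve (\ref{eqn:curve}), and the main theorem is proved in section 3. In section 4 we discuss its consequences and turn to arbitrary odd $p$. There we construct counterexamples over false Tate extensions of number fields. We also show that the conjecture of \cite{CS} for curves with complex multiplication would imply Iwasawa's conjecture $\mu=0$ for all number fields.

\section{Selmer groups modulo $p$}

In this section $p$ is any odd prime, and the following data are given.
\begin{enumerate}[(a)]
\item An elliptic curve $E$ over a number field $F$ with good ordinary reduction at all primes above $p$ and with $E[p]\subseteq E(F)$. We assume that $E[p]=C\oplus C'$, where for each $v\mid p$ the kernel of reduction $C_v\subseteq E[p]$ is either $C$ or $C'$. We let $\Si$ and $\Si'$ be the sets of $v\mid p$ with $C_v=C$ and $C_v=C'$, respectively.
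\item A Galois extension $F_\infty/F$ that contains $\mu_{p^\infty}$ and is unramified outside a finite set, and whose group $U$ is a torsionfree pro-$p$ $p$-adic Lie group. We put $U_1=\Gal(F_\infty/F^\cyc)$.
\item A totally complex subfield $F_0$ of $F$ over which $E$ is defined, such that $F_\infty/F_0$ is Galois with group $U\times Z$, where $Z\simeq\Gal(F/F_0)$ acts faithfully on $E[p]$ by scalars. We allow $F_0=F$.
\end{enumerate}
We regard $Z$ as a subgroup of $\mu_{p-1}\subseteq\Z_p^\times$. For a $p$-primary $Z$-module $M$ we write $M^{(i)}$ for the direct summand on which each $z\in Z$ acts as $z^i$. Let $S$ be a finite set of places of $F_0$ that contains the places above $p\infty$, those ramified in $F_\infty$, and those of bad reduction. We write $G_S(L)$ for the Galois group of the maximal extension of $L$ unramified outside $S$. In all limits, $L$ runs through the finite Galois extensions of $F_0$ with $F\subseteq L\subseteq F_\infty$.

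For $w\mid p$ let $D_w$ be the group of $p$-power torsion points on the reduction of $E$, and for $w\nmid p$ let $D_w=E[p^\infty]$. By a theorem of Coates and Greenberg \cite[\S4]{CG}, the $p^\infty$-Selmer group $\Sel=\Sel(E/F_\infty)$ is the kernel of
\begin{equation}\label{eqn:Sel}
 \lambda:H^1(G_S(F_\infty),E[p^\infty])\longrightarrow J:=\varinjlim_L\bigoplus_{w\in S(L)}H^1(L_w,D_w).
\end{equation}
Let $Y$ be the Pontryagin dual of $\Sel^{(-1)}$. It is a direct summand of $X(E/F_\infty)$. We also put
\[
 \fS_\Si:=\varprojlim_L\ \ker\Big(H^1(G_S(L),\F_p)\to\bigoplus_{w\in\Si(L)}H^1(L_w,\F_p)\Big),
\]
where the limit is taken with respect to corestriction, and we define $\fS_{\Si'}$ in the same way.

\begin{prop}\label{prop:divisible}
Suppose that $\fS_\Si^Z=\fS_{\Si'}^Z=0$. Then $Y$ is a torsion $\La(U)$-module and $Y(p)=0$.
\end{prop}

\begin{proof}
Define $\lambda_1:H^1(G_S(F_\infty),E[p])\to J_1$ as in (\ref{eqn:Sel}), with $D_w[p]$ in place of $D_w$. At finite level the maps $H^1(L_w,E[p])\to H^1(L_w,D_w[p])$ are surjective. Under local duality, the annihilator of the kernel is $H^1(L_w,C_w)$ if $w\mid p$, and the whole group otherwise. The local groups $H^2(L_w,E[p])$ vanish in the direct limit, since $F_\infty$ contains $F^\cyc$. So the Poitou--Tate sequence \cite[Chapter VIII, \S6]{NSW} gives a $Z$-equivariant exact sequence
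\[
 H^1(G_S(F_\infty),E[p])\xrightarrow{\lambda_1}J_1\longrightarrow\fS^\vee\longrightarrow H^2(G_S(F_\infty),E[p])\longrightarrow0,
\]
where $\fS=(\fS_{\Si'}\otimes C)\oplus(\fS_\Si\otimes C')$ and $\vee$ denotes the Pontryagin dual. Our hypothesis means that $\fS^{(1)}=0$. Hence $\lambda_1^{(-1)}$ is surjective and $H^2(G_S(F_\infty),E[p])^{(-1)}=0$.

Let $s\in\Sel^{(-1)}$. By the vanishing of $H^2$ we have $s=ps'$ for some $s'\in H^1(G_S(F_\infty),E[p^\infty])^{(-1)}$. Then $\lambda(s')$ is killed by $p$ and so comes from $J_1^{(-1)}$. By the surjectivity of $\lambda_1^{(-1)}$ we can subtract from $s'$ a class of order dividing $p$ to obtain an element of $\Sel^{(-1)}$. Thus $\Sel^{(-1)}$ is divisible, that is, $Y(p)=0$.

The corank of a cofinitely generated discrete $\F_p[[U]]$-module $M$ is equal to $\sum_i(-1)^i\dim H^i(U,M)$; see \cite{Ho}. By the Hochschild--Serre spectral sequence, the alternating sum of the coranks of the groups $H^i(G_S(F_\infty),E[p])^{(-1)}$ is therefore the Euler characteristic of $G_S(F_0)$ with coefficients in a two-dimensional $\F_p$-vector space. By Tate's formula this is $-[F_0:\Q]$. The terms with $i=0$ and $i=2$ vanish, so the source of $\lambda_1^{(-1)}$ has corank $[F_0:\Q]$. All finite places have infinite decomposition groups in $U$, so the local $H^0$-terms have corank $0$. The same argument with Tate's local formula thus shows that $J_1^{(-1)}$ has corank $[F_0:\Q]$. It also follows that $\ker(J_1\to J)$ has corank $0$, since this kernel is made up of the finite groups $D_w(F_{\infty,w})/p$. Every element of $\Sel^{(-1)}[p]$ lifts to a class that $\lambda_1^{(-1)}$ maps into this kernel. We conclude that $Y/pY$ is a torsion $\F_p[[U]]$-module. Hence $Y$ is a torsion $\La(U)$-module.
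\end{proof}

\begin{prop}\label{prop:large}
Suppose that $F_0$ contains a real quadratic field $K$ in which $p=\fp\fp'$ splits, and that $\Si$ is the set of primes above $\fp$. Then $Y$ is not finitely generated over $\La(U_1)$.
\end{prop}

\begin{proof}
Let $K_n$ be the $n$-th layer of $K^\cyc/K$. Its unit group modulo $p$-th powers has dimension $2p^n-1$. There is one prime of $K_n$ above $\fp$, and the local units at this prime modulo $p$-th powers have dimension $p^n$. So the units that are $p$-th powers at this prime give a subspace of $H^1(K_n,\mu_p)$ of dimension at least $p^n-1$. This subspace injects into $H^1(K^\cyc,\mu_p)$, as $\mu_p\not\subseteq K^\cyc$. The kernel of restriction from $K^\cyc$ to $F_\infty$ is the finite group $H^1(\Gal(F_\infty/K^\cyc),\mu_p)$. We thus obtain infinitely many classes in $H^1(F_\infty,\mu_p)$ that are fixed by $U_1\times Z$, unramified outside $p$, and trivial above $\fp$. They are also trivial at all $w\nmid p$, since $F_{\infty,w}$ has no unramified extension of degree $p$.

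Choose an isomorphism of groups $\mu_p\simeq C'$ and map these classes to $H^1(F_\infty,E[p^\infty])$. This map has finite kernel. The images lie in the kernel of (\ref{eqn:Sel}), because $C'$ is the kernel of reduction above $\fp'$. An element $z\in Z$ acts on $\mu_p$ as $z^2$ and on $C'$ as $z$, so it acts on the images as $z^{-1}$. Hence $\Sel^{(-1)}[p]^{U_1}$ is infinite. Dually, $(Y/pY)_{U_1}$ is infinite.
\end{proof}

We will use the following two facts about tame primes.

\begin{lem}\label{lem:tame}
Let $k$ be a number field and let $k_\infty/k$ be a Galois extension that contains $k^\cyc$. Put $\Om=\F_p[[\Gal(k_\infty/k)]]$, with $G_k$ acting by left multiplication. Let $v\nmid p$ be a prime of $k$ and let $w$ be a prime of $k_\infty$ above $v$.
\begin{enumerate}[(i)]
\item If $v$ is unramified in $k_\infty$, then every continuous cocycle $G_k\to\Om$ vanishes on the inertia groups at $v$.
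\item If the absolute Galois group of $k_{\infty,w}$ has order prime to $p$, then $H^1(k_v,\Om)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), the restriction of the cocycle to inertia is an equivariant homomorphism that factors through $\mu_p$. Its values are thus fixed by the $(p-1)$-th power of Frobenius. This element has infinite order and so has no non-zero fixed vector in $\Om$. In (ii), Shapiro's lemma and local duality show that $H^1(k_v,\Om)$ is dual to a module coinduced from $H^1(k_{\infty,w},\mu_p)=0$.
\end{proof}

\section{The curve and its division fields}

In this section and the next, $p=5$ and $E$ is the curve (\ref{eqn:curve}). We write $\ell$ for the prime $7079$. The invariants of the given equation are
\[
 c_4=29\cdot102\cdot4244\cdot7324,\quad \Delta_E=29^3\cdot7^5\cdot\ell^5,\quad
 j(E)=\frac{(102\cdot4244\cdot7324)^3}{(7\ell)^5}.
\]
So $E$ has multiplicative reduction at $7$ and $\ell$, and in particular it has no complex multiplication. At $29$ it has potentially good reduction, and inertia acts on the Tate module through a cyclic subgroup of $\SL_2(\Z_5)$ of order $4$. The reduction at $5$ is $y^2+y=x^3-x$. This curve has $8$ points over $\F_5$ and is therefore ordinary.

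We put
\[
 K=\Q(\sqrt{29}),\qquad \beta=\frac{7+\sqrt{29}}2,\qquad \ve=\beta-1,
\]
so that $\beta^2=7\beta-5$. The field $K$ has class number $1$, and $\ve$ is a fundamental unit of norm $-1$. The prime $5$ splits as $\fp\fp'$ with $\fp=(\beta)$, the prime $7$ splits, and $\fl=(\ell)$ is inert. We have
\begin{equation}\label{eqn:mod25}
 \beta\equiv17,\qquad\ve\equiv16\pmod{\fp'^2}.
\end{equation}

\begin{lem}\label{lem:lines}
We have $E[5]=C\oplus C'$, where $C$ and $C'$ are $K$-rational subgroups of order $5$ that are interchanged by $\Gal(K/\Q)$. They can be labelled so that $C$ is the kernel of reduction at $\fp$, and $C'$ is the kernel of reduction at $\fp'$.
\end{lem}

\begin{proof}
The modular curve $Y_0(5)$ has a coordinate $h$ with $j=(h^2+10h+5)^3/h$. If $s^2-ts+5=0$ and $h=s^3/(t^2+5t+5)$, a direct calculation gives
\[
 \frac{(h^2+10h+5)^3}{h}=\frac{(t+5)^3(t^2-5)^3(t^2+5t+10)^3}{(t^2+5t+5)^5}.
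\]
This is the standard parametrization for the normalizer of a split Cartan subgroup; see \cite{Zy}. For $t=67/7$ the right hand side is $j(E)$, and $s=(67+11\sqrt{29})/14$. Since $s^3=(t^2-5)s-5t$, we have $h\in K\setminus\Q$. As $j(E)\ne0,1728$, the point $h$ and its conjugate give the subgroups $C$ and $C'$. Inertia at $\fp$ acts on $E[5]$ through two distinct characters. So $C$ and $C'$ are the only stable lines, and one of them is the kernel of reduction. The assertion for $\fp'$ follows by conjugation.
\end{proof}

Let $\varphi$ and $\varphi'$ be the characters of $G_K$ on $C$ and $C'$. Their product is the mod $5$ cyclotomic character $\omega$. The pair $(\varphi,\varphi')$ restricts to $(\omega,1)$ on inertia at $\fp$, and to $(1,\omega)$ on inertia at $\fp'$. We put
\[
 \alpha=\varphi/\varphi',\qquad\delta=\varphi^2,\qquad\delta'=\varphi'^2 .
\]
Then $\alpha$ has order $4$, and
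\[
 \alpha=\delta'\omega,\qquad\alpha^2=\omega^2,\qquad\alpha^3=\delta\omega .
\]
Since $K$ is real, $\alpha$ takes the value $-1$ on every complex conjugation. We call $1$ and $\omega^2$ the \emph{even} characters, and $\delta\omega$ and $\delta'\omega$ the \emph{odd} characters.

The module $E[5]$ is unramified at $7$ and $\ell$, since $\Delta_E$ has valuation $5$ there. Over $K$, inertia at $29$ acts on the Tate module through $\pm1$. So $\alpha$ is unramified outside $5$. It follows that $\delta$ is a totally even quadratic character whose only ramified prime is $\fp$. Since $K$ has narrow class number $1$, the field cut out by $\delta$ is
\[
 N=K(\theta),\qquad\theta^2=\beta .
\]

Choose a basis of the Tate module that lifts bases of $C$ and $C'$, and let $\rho:G_\Q\to\GL_2(\Z_5)$ be the resulting representation. Put $U=1+5M_2(\Z_5)$.

\begin{lem}\label{lem:image}
The group $\rho(G_K)$ consists of all invertible matrices that are diagonal modulo $5$. The decomposition groups of $G_K$ at $\fl$ map into $U$. The inertia group at $\fl$ contains an element $\tau_\fl$ with
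\[
 \rho(\tau_\fl)\equiv1+5\begin{pmatrix}n_0&n_+\\ n_-&-n_0\end{pmatrix}\pmod{25},\qquad n_0,n_+,n_-\in\F_5^\times .
\]
\end{lem}

\begin{proof}
By Tate's uniformization there is an element $\tau_\fl$ of inertia with $\rho(\tau_\fl)=1+5\nu$, where $\nu$ is nilpotent and non-zero modulo $5$. The kernel of $\nu$ on $E[5]$ is stable under a Frobenius element of $G_\Q$ at $\ell$. This element interchanges $C$ and $C'$, since $\ell$ is inert in $K$. So the kernel is neither $C$ nor $C'$, and all entries of $\nu$ are units. The same Frobenius element has eigenvalues $\pm(1,\ell)$, and $\ell\equiv-1\pmod5$. Its square therefore acts trivially on $E[5]$. This proves the second and third assertions.

The inertia groups at $\fp$ and $\fp'$ generate the whole diagonal torus modulo $5$. The image of $\rho(G_K)\cap U$ in $U/U^5=M_2(\F_5)$ is stable under this torus and contains $\nu$. The torus acts on the three components of $\nu$ through the distinct characters $1,\alpha,\alpha^{-1}$, so the image contains all matrices of trace zero. Moreover, the determinant maps $\rho(G_K)\cap U$ onto $1+5\Z_5$. Hence $\rho(G_K)\cap U$ surjects onto the Frattini quotient $U/U^5$ and is equal to $U$.
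\end{proof}

We next list some elements of $K$, $K(\sqrt5)$ and $N$. Put
\begin{gather*}
 \pi=\beta\ve^{-2}=25-4\beta,\qquad\eta_1=\frac{1+\sqrt5}2,\qquad\eta_2=12+\sqrt{145},\\
 u_1=\frac{\theta+1}{\theta-1},\qquad u_2=\frac{\beta-3+\theta}2,\qquad v_1=u_1u_2,\qquad v_2=u_1^2u_2 .
\end{gather*}
The elements $u_1$ and $u_2$ have norm $1$ over $K$, and they are units. Indeed, $\theta\pm1$ has norm $-\ve$, and $u_2$ has trace $\beta-3$. The residue field at $\fl$ is $\F_{\ell^2}=\F_\ell(\beta)$. In this field
\[
 3058^2=5,\qquad(2806-200\beta)^2=\beta .
\]
So $\fl$ splits in $K(\sqrt5)$ and in $N$. We fix the primes above $\fl$ that are determined by $\sqrt5\mapsto3058$ and $\theta\mapsto2806-200\beta$.

\begin{lem}\label{lem:residues}
None of $\pi,\eta_2,v_1,v_2$ is a fifth power in $\F_{\ell^2}$, whereas $\eta_1$ is.
\end{lem}

\begin{proof}
The residue of $\eta_1$ lies in $\F_\ell^\times$, whose order is prime to $5$. For $u\in\F_{\ell^2}^\times$ put $V_n=u^{n(\ell-1)}+u^{-n(\ell-1)}\in\F_\ell$. Since $\ell+1=5\cdot1416$, the element $u$ is a fifth power if and only if $V_{1416}=2$. We have
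\[
 V_1=\Tr(u)^2/\Nm(u)-2,\qquad V_{2n}=V_n^2-2,\qquad V_{2n+1}=V_nV_{n+1}-V_1,
\]
where trace and norm are taken from $\F_{\ell^2}$ to $\F_\ell$. These formulae give the following values; note that $1416=24\cdot59$.
\[
\begin{array}{c|c|r|r|r|r|r}
 u&\text{residue}&\Tr(u)&\Nm(u)&V_1&V_{59}&V_{1416}\\ \hline
 \pi&25-4\beta&22&5&5758&5817&2010\\
 \eta_2&12+3058(2\beta-7)&24&-1&6501&2752&5068\\
 v_1&2354+633\beta&2060&1754&464&1028&2010\\
 v_2&1401+2695\beta&430&5731&449&4911&5068
\end{array}
\]
(As a check, $2010$ and $5068$ are the two roots of $x^2+x-1$ in $\F_\ell$.)
\end{proof}

\begin{prop}\label{prop:arith}
Let $v\in\{\fp,\fp'\}$ and let $c\in H^1(K,\chi)$ be a class that is trivial at $v$. Then $c=0$ in each of the following cases.
\begin{enumerate}[(i)]
\item $\chi$ is even, and $c$ is unramified outside $5\cdot7\cdot\ell$.
\item $\chi$ is odd, $c$ is unramified outside $5$, and $c$ is trivial at $\fl$.
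\end{enumerate}
\end{prop}

\begin{proof}
The group $\Gal(K/\Q)$ interchanges $\fp$ and $\fp'$, interchanges the two odd characters, and fixes $\fl$ and the even characters. So in (i) we may assume that $v=\fp$. In (ii) we may assume that $\chi=\delta\omega$, provided that we treat both choices of $v$.

(i) A class can ramify at a prime $\fq\mid7$ only if $\chi$ takes the value $7\equiv2$ on Frobenius at $\fq$. Since $\chi^2=1$, the class $c$ is unramified at $\fq$. It is thus unramified outside $\fp'\fl$.

First let $\chi=1$. By class field theory it suffices to show that $\ve$ and the generator $\pi$ of $\fp$ span the two-dimensional space
\[
 \big((\fo_K/\fp'^2)^\times\times(\fo_K/\fl)^\times\big)\otimes\F_5 .
\]
By (\ref{eqn:mod25}) we have $\ve^4\equiv11$ and $\pi^4\equiv7^4\equiv1$ modulo $\fp'^2$. By Lemma \ref{lem:residues}, $\pi$ is non-trivial in the second factor. So these two elements are independent.

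Now let $\chi=\omega^2$, which cuts out $K(\sqrt5)$. The fields $\Q(\sqrt5)$ and $\Q(\sqrt{145})$ have class numbers $1$ and $4$. So the $\chi$-part of the $5$-class group of $K(\sqrt5)$ is trivial. Modulo fifth powers, the $\chi$-part of the local units above $\fp'$ is one-dimensional, and so is the $\chi$-part of the local units above $\fl$. By class field theory it suffices to show that global units span the sum of these two spaces. The units $\eta_1$ and $\eta_2$ have norm $-1$ over $K$ and so lie in the $\chi$-part. As $\eta_1^4\not\equiv1\pmod5$ in $\Z_5[\sqrt5]$, the unit $\eta_1$ is non-trivial above $\fp'$. By Lemma \ref{lem:residues}, $\eta_1$ is trivial above $\fl$ and $\eta_2$ is not. This proves (i).

(ii) We first show that $N$ has class number $1$. The element $(\ve+\theta)/2$ is a root of $x^2-\ve x+\ve$, which has discriminant $\beta$. So the totally real field $N$ has discriminant $5\cdot29^2$, and its Minkowski bound is less than $7$. The primes $2$ and $3$ are inert in $K$. The above polynomial is irreducible modulo $2$, and $\fp'$ is inert in $N$ by (\ref{eqn:mod25}). Hence the only prime ideal of norm less than $7$ is the principal ideal $(\theta)$.

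By Kummer theory, the classes in $H^1(K,\delta\omega)$ that are unramified outside $5$ now form the $\delta$-part $W$ of $\fo_N[1/5]^\times\otimes\F_5$. Neither $\fp$ nor $\fp'$ splits in $N$, so $\dim W=3-1=2$. The classes of $u_1$ and $u_2$ lie in $W$. At the prime $(\theta)$ above $\fp$ we have
\[
 u_1\equiv-(1+2\theta),\qquad u_2\equiv1-2\theta\pmod{\theta^2}.
\]
At the prime above $\fp'$ we have $\theta^2\equiv17$, $u_1\equiv-2-3\theta$ and $u_2\equiv7+13\theta$ modulo $25$, so that
\[
 u_1^3\equiv-(1-5\theta),\qquad u_2^3\equiv1+10\theta\pmod{25}.
\]
Consequently, $u_1^au_2^b$ can be a fifth power above $\fp$ only if $a\equiv b$, and it can be a fifth power above $\fp'$ only if $a\equiv2b$ modulo $5$. In particular, $u_1$ and $u_2$ form a basis of $W$. A class that is trivial at $\fp$ is a power of $v_1$, and a class that is trivial at $\fp'$ is a power of $v_2$. By Lemma \ref{lem:residues}, such a class is trivial at $\fl$ only if it is zero.
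\end{proof}

\section{The counterexample}

Let $F=\Q(E[5])$ and $F_\infty=\Q(E[5^\infty])$. By Lemma \ref{lem:image} we have $\Gal(F_\infty/F)=U$, and $\rho(G_K)$ contains the group $Z=\mu_4$ of scalars. The field $F_0=F^Z$ is cut out by $\alpha$ over $K$ and is thus totally complex. So we are in the situation of section 1. Here $\Si$ and $\Si'$ consist of the primes above $\fp$ and $\fp'$, and $U_1=U\cap\SL_2(\Z_5)$. We take for $S$ the places above $5\cdot7\cdot29\cdot\ell\cdot\infty$.

The extension $F_\infty^Z/K$ is unramified at all finite primes not dividing $5\cdot7\cdot\ell$. Its Galois group is
\[
 P=\rho(G_K)/Z=(\Gamma\times U_1)\rtimes\Delta .
\]
Here $\Gamma=1+5\Z_5$ is the group of scalars in $U$, and $\Delta$ is the image of the diagonal matrices of finite order. The group $\Delta$ is cyclic of order $4$, and its characters are the powers of $\alpha$. Let $\iota\in\Delta$ be the class of $\mathrm{diag}(1,-1)$. It acts as $1$ on the even characters and as $-1$ on the odd ones.

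Put $\Om=\F_5[[P]]$. By Shapiro's lemma we have
\begin{equation}\label{eqn:shapiro}
 \fS_\Si^Z=\ker\big(H^1(G_S(K),\Om)\to H^1(K_\fp,\Om)\big),
\end{equation}
and likewise for $\Si'$ and $\fp'$.

Choose a generator $\gamma$ of $\Gamma$ and put $T=\gamma-1$. Let $I$ be the augmentation ideal of $\F_5[[U_1]]$. We filter $\Om$ by the two-sided ideals
\[
 \Om_n=\sum_{i+6j\ge n}T^iI^j\Om,\qquad n\in\Z .
\]
The group $U_1$ is uniform, and $1+5A\mapsto A$ identifies $U_1/U_1^5$ with $\mathfrak{sl}_2(\F_5)$. So the $I$-adic graded ring of $\F_5[[U_1]]$ is the symmetric algebra of $\mathfrak{sl}_2(\F_5)$ by \cite[Theorem 7.24]{DDMS}. It follows that $\gr\Om$ is a free left module over a polynomial ring
\[
 \F_5[T,x_0,x_+,x_-],\qquad\deg T=1,\quad\deg x_0=\deg x_\pm=6 .
\]
Here $x_0$ corresponds to $\mathrm{diag}(1,-1)$, and $x_+$ and $x_-$ to the two off-diagonal matrix units. The element $\iota$ commutes with $T$ and $x_0$ and anticommutes with $x_+$ and $x_-$. We call an element of $\gr\Om$ even or odd if left multiplication by $\iota$ acts on it as $1$ or $-1$, respectively.

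\begin{lem}\label{lem:leading}
Let $\sigma_\fl$ and $\sigma_\fq$ be Frobenius elements of $G_K$ at $\fl$ and at a prime $\fq\mid7$. The following holds in $\Om$.
\begin{enumerate}[(i)]
\item The leading term of $\sigma_\fl-1$ is a non-zero scalar multiple of $T$.
\item The leading term of $\sigma_\fq^4-1$ is a non-zero scalar multiple of $T^5$.
\item The leading term of $\tau_\fl-1$ is $n_0x_0+n_+x_++n_-x_-$.
\item For every $\tau$ in an inertia group at $\fq$ or $\fl$ we have $\tau-1\in\Om_6$.
\end{enumerate}
\end{lem}

\begin{proof}
Both $\sigma_\fl$ and $\sigma_\fq^4$ map into $U$. Their determinants are $\ell^2$ and $7^4$, and the $5$-adic valuations of $\ell^2-1$ and $7^4-1$ are $1$ and $2$. So their components in $\Gamma$ generate $\Gamma$ and $\Gamma^5$, respectively. Their components in $U_1$ are congruent to $1$ modulo $\Om_6$. This gives (i) and (ii). Part (iii) follows from Lemma \ref{lem:image}, and (iv) holds because these inertia groups map into $U_1$.
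\end{proof}

\begin{prop}\label{prop:vanishing}
We have $\fS_\Si^Z=\fS_{\Si'}^Z=0$.
\end{prop}

\begin{proof}
Let $v\in\{\fp,\fp'\}$ and fix a decomposition group $G_v$. By (\ref{eqn:shapiro}) it suffices to show that every continuous cocycle $c:G_S(K)\to\Om$ that vanishes on $G_v$ is zero. Suppose that $c\ne0$, and let $m$ be the largest integer such that $c$ takes values in $\Om_m$. By Lemma \ref{lem:tame}(i), $c$ is unramified outside $5\cdot7\cdot\ell$. Above $7$ and $\ell$, the completions of $F_\infty$ contain all $5$-power roots of unity and of the Tate parameter. So Lemma \ref{lem:tame}(ii) applies, and $c$ is a coboundary on the decomposition groups at $\fl$ and at each $\fq\mid7$.

Note also that each non-trivial power $\chi$ of $\alpha$ is non-trivial on $G_v$. Hence, for any power $\chi$ of $\alpha$, a coboundary with values in $\chi$ that vanishes on $G_v$ is identically zero. So Proposition \ref{prop:arith} holds for cocycles that vanish on $G_v$, and not only for their classes.

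We first claim that
\begin{equation}\label{eqn:even}
 (1+\iota)\,c(g)\in\Om_{m+6}\qquad\text{for all }g\in G_S(K).
\end{equation}
The group $U_1$ acts trivially on $\Om_m/\Om_{m+6}$, so $P$ acts through the abelian group $\Gamma\times\Delta$. Therefore $(1+\iota)c$ defines a cocycle with values in the finite module $(1+\iota)(\Om_m/\Om_{m+6})$, all of whose composition factors are even characters. This cocycle vanishes on $G_v$. By Proposition \ref{prop:arith}(i) and induction on the length of the module, it is zero. This proves (\ref{eqn:even}).

Now consider the non-zero cocycle
\[
 \bar c:G_S(K)\longrightarrow\Om_m/\Om_{m+1}
\]
induced by $c$. The group $U$ acts trivially on the target. By (\ref{eqn:even}), $\bar c$ takes values in a direct sum of odd characters. We will show that $\bar c$ is unramified above $7$ and vanishes on the decomposition group at $\fl$. This contradicts Proposition \ref{prop:arith}(ii).

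On the decomposition group at $\fq\mid7$, write $c(g)=(g-1)w$ with $w\in\Om$. Since $(\sigma_\fq^4-1)w\in\Om_m$, Lemma \ref{lem:leading}(ii) gives $w\in\Om_{m-5}$. By Lemma \ref{lem:leading}(iv) we then have $c(\tau)\in\Om_{m+1}$ for all $\tau$ in the inertia group. So $\bar c$ is unramified at $\fq$.

On the decomposition group at $\fl$, we likewise write $c(g)=(g-1)w$. By Lemma \ref{lem:leading}(i) we have $w\in\Om_{m-1}$. Let $\bar w$ be its image in $\Om_{m-1}/\Om_m$. Then $\bar c(\sigma_\fl)$ is a non-zero scalar multiple of $T\bar w$. Since $\bar c(\sigma_\fl)$ is odd, so is $\bar w$. By Lemma \ref{lem:leading}(iii), the element $c(\tau_\fl)$ lies in $\Om_{m+5}$, and its image in $\Om_{m+5}/\Om_{m+6}$ is
\[
 n_0x_0\bar w+(n_+x_++n_-x_-)\bar w .
\]
The first summand is odd and the second is even. By (\ref{eqn:even}) the second summand vanishes. As $n_+x_++n_-x_-\ne0$ and $\gr\Om$ is free over the polynomial ring, we obtain $\bar w=0$, that is, $w\in\Om_m$. The decomposition group at $\fl$ maps into $U$ and so acts trivially on $\Om_m/\Om_{m+1}$. Hence $\bar c$ vanishes on it, as desired.
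\end{proof}

\begin{theo}\label{thm:main}
Let $E/\Q$ be the elliptic curve (\ref{eqn:curve}). It has no complex multiplication and has good ordinary reduction at $5$. Put $F_\infty=\Q(E[5^\infty])$, $G=\Gal(F_\infty/\Q)$ and $H=\Gal(F_\infty/\Q^\cyc)$. Then the $\La(G)$-module $X(E/F_\infty)$ has a direct summand $Y$ with the following properties.
\begin{enumerate}[(i)]
\item $Y$ is a torsion $\La(G)$-module.
\item $Y$ has no non-zero $\Z_5$-torsion.
\item $Y$ is not finitely generated over $\La(H)$.
\end{enumerate}
In particular, $X(E/F_\infty)$ does not belong to $\MH$, and \cite[Conjecture 5.1]{CFKSV} is false.
\end{theo}

\begin{proof}
Let $Y$ be as in section 1. Since $Z$ is central in $G$, it is a direct summand of $X=X(E/F_\infty)$ as a $\La(G)$-module. Propositions \ref{prop:divisible} and \ref{prop:vanishing} give (i) and (ii). Proposition \ref{prop:large} gives (iii), as $U_1$ is open in $H$. By (ii), the module $Y$ is also a direct summand of $X/X(5)$. So $X/X(5)$ is not finitely generated over $\La(H)$.
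\end{proof}

\begin{rem}
Twisting $E$ by a quadratic character that is unramified at $5$ does not change $\rho(G_K)$, the field $F_\infty^Z$, or the lines $C$ and $C'$. After enlarging $S$, the proof therefore applies to all these twists. This gives infinitely many counterexamples over $\Q$.
\end{rem}

\section{Consequences and other primes}

\subsection{Characteristic elements}

By \cite[Proposition 2.3]{CFKSV}, the category $\MH$ consists of the finitely generated modules that are torsion for the canonical Ore set $S^*$ of loc.\ cit. So Theorem \ref{thm:main} has the following consequence.

\begin{cor}
For the curve (\ref{eqn:curve}) and $p=5$, the localization $X(E/F_\infty)_{S^*}$ is non-zero. Hence $X(E/F_\infty)$ has no characteristic element in $K_1(\La(G)_{S^*})$ in the sense of \cite[\S3]{CFKSV}, and the main conjecture \cite[Conjecture 5.8]{CFKSV} cannot hold for this curve as it is formulated.
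\end{cor}

\begin{rem}
The quotient $G/U_1$ has dimension $1$, so its completed group algebra is an order over $\Z_5[[T]]$ of the kind considered in \cite{Ni}. The proof of Proposition \ref{prop:large} shows that the coinvariants $Y_{U_1}$ do not vanish at the height one prime $(5)$. On the other hand, $Y$ itself is torsion and has no $\Z_5$-torsion. So the support at $(5)$ appears only on descent to dimension $1$.
\end{rem}

\subsection{False Tate extensions}

Now let $p$ be any odd prime. If $F$ contains $\mu_p$, we call $F(\mu_{p^\infty},m^{1/p^\infty})$ with $m\in F^\times$ a \emph{false Tate extension} of $F$ whenever its Galois group has dimension $2$. The inertia group at $7079$ can be replaced by inertia groups at primes dividing $m$, which we are free to choose. We choose them in the manner of Taylor and Wiles \cite{TW}.

\begin{theo}\label{thm:falseTate}
Let $E/F$ satisfy condition (a) of section 1, and suppose that
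\begin{equation}\label{eqn:balanced}
 \sum_{v\in\Si}[F_v:\Q_p]=\sum_{v\in\Si'}[F_v:\Q_p].
\end{equation}
Then there is a false Tate extension $F_\infty/F$ such that $X(E/F_\infty)$ is a torsion module without non-zero $\Z_p$-torsion.
\end{theo}

\begin{proof}
We apply Proposition \ref{prop:divisible} with $F_0=F$. So we have to choose $m$ such that $\fS_\Si=\fS_{\Si'}=0$. Let $R=\F_p[[\Gal(F^\cyc/F)]]\simeq\F_p[[T]]$, with field of fractions $k$. We let $g\in G_F$ act on $R$ through its image $\gamma_g\in R^\times$. Let $A_\Si\subseteq H^1(F,R)$ be the finitely generated $R$-module of classes that are unramified outside $p$ and trivial at $\Si$, and define $A_{\Si'}$ similarly.

A class killed by $T$ comes from $H^0(F,R/T)$, and this group injects into $H^1(F_v,R)$ for every $v\mid p$. So $A_\Si$ and $A_{\Si'}$ are free. Since $\mu_p\subseteq F$, the Cartier dual of $R/T^e$ is $R/T^e$ with the inverse action. We apply Poitou--Tate duality and the Euler characteristic formulae to $R/T^e$ and let $e$ tend to infinity. This gives
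\[
 \operatorname{rank}A_\Si-\operatorname{rank}A_{\Si'}=\sum_{v\in\Si'}[F_v:\Q_p]-\tfrac12[F:\Q]=0 .
\]
Let $n$ be the common rank. Choose cocycles $x_1,\dots,x_n$ that represent a basis of $A_\Si$. Apply the involution $\gamma_g\mapsto\gamma_g^{-1}$ to cocycles representing a basis of $A_{\Si'}$, and call the results $y_1,\dots,y_n$. These are cocycles for the inverse action on $R$.

Let $M$ be the compositum of $F^\cyc$ and the Hilbert class field of $F$. As $\Gal(M/F)$ is abelian and acts non-trivially on $k$, we have $H^1(\Gal(M/F),k)=0$. So the $x_i$ restrict to $k$-linearly independent homomorphisms on $G_M$, and so do the $y_i$. A group is not the union of two proper subgroups. We can therefore choose $g_1,\dots,g_n\in G_M$ one after the other such that $\det(x_i(g_j))$ and $\det(y_i(g_j))$ are both non-zero. Let $d$ and $d'$ be their $T$-adic valuations. By Chebotarev's theorem there are distinct principal primes $\fl_1,\dots,\fl_n$ not dividing $p$, with Frobenius elements $\sigma_j$ so close to $g_j$ that
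\begin{equation}\label{eqn:close}
 \operatorname{ord}_T\det(x_i(\sigma_j))=d,\quad\operatorname{ord}_T\det(y_i(\sigma_j))=d',\quad\gamma_{\sigma_j}\equiv1\bmod T^{d+d'+1}.
\end{equation}
Let $m$ be a generator of $\fl_1\cdots\fl_n$; if $n=0$, take $m=p$. Put $F_\infty=F(\mu_{p^\infty},m^{1/p^\infty})$ and $\Om=\F_p[[U]]$. The conditions (\ref{eqn:close}) are symmetric in $\Si$ and $\Si'$, so it suffices to show that $\fS_\Si=0$. We view $\fS_\Si$ as a subgroup of $H^1(G_S(F),\Om)$.

Let $h$ generate $U_1\simeq\Z_p$ and put $u=h-1$. Then $\Om/\Om u=R$. If $c\in\fS_\Si$ maps to zero in $H^1(G_S(F),R)$, then $c=c_1u$ for some class $c_1$. As $H^0(F_v,R)=0$, right multiplication by $u$ is injective on $H^1(F_v,\Om)$ for $v\in\Si$. Hence $c_1\in\fS_\Si$. Now suppose that $\fS_\Si\ne0$. Since $\bigcap_i\fS_\Si u^i=0$, there is then a class $c\in\fS_\Si$ with non-zero image in $H^1(G_S(F),R)$. By Lemma \ref{lem:tame}(i) this image lies in $A_\Si$. In particular, $n>0$.

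We identify $\Gal(F^\cyc/F)$ with a complement of $U_1$ in $U$. Then $\Om/\Om u^2=R\oplus uR$, and the Galois action is
\[
 g(r,r')=(\gamma_gr,\ \gamma_gr'+\xi(g)\gamma_gr),
\]
where $\xi:G_F\to\F_p$ is a Kummer character of $m$. We reduce $c$ modulo $\Om u^2$, divide by a power of $T$, and add a coboundary. This yields a cocycle $(x,x')$ with values in $k\oplus k$ and with bounded denominators, such that
\[
 x=\sum_ia_ix_i,\qquad a_i\in R\ \text{ not all divisible by }T .
\]
Since $x$ takes values in $R$, the function $z=x'\bmod R$ is a cocycle with values in a finite submodule of $k/R$.

We now sum the local invariants of $z\cup y_i$. At $v\in\Si'$ the class $y_i$ is trivial. At $v\in\Si$ the cocycle $(x,x')$ is the coboundary of a pair $(b,b')$. Here $b\in R$, because $x$ is a local coboundary in $R$ and $H^0(F_v,k)=0$. So $z$ is the coboundary of $b'\bmod R$. At the primes not dividing $pm$, both $z$ and $y_i$ are unramified by Lemma \ref{lem:tame}(i). At $\fl_j$, Lemma \ref{lem:tame}(ii) shows that $(x,x')$ is the coboundary of a pair $(b_j,b_j')$. Thus
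\[
 x(\sigma_j)=(\gamma_{\sigma_j}-1)b_j,\qquad x'(\tau)=\xi(\tau)b_j\quad\text{for $\tau$ in the inertia group}.
\]
The character $\xi$ is ramified at $\fl_j$ and $y_i$ is not. So the invariant of $z\cup y_i$ at $\fl_j$ is $e_jb_jy_i(\sigma_j)\bmod R$, where $e_j\in\F_p^\times$ does not depend on $i$. By the global reciprocity law,
\[
 \sum_je_jb_jy_i(\sigma_j)\in R\qquad\text{for }1\le i\le n .
\]
Now (\ref{eqn:close}) gives first $b_j\in T^{-d'}R$, then $x(\sigma_j)\in T^{d+1}R$ for all $j$, and finally $a_i\in TR$ for all $i$. This is a contradiction.
\end{proof}

\begin{cor}
For every odd prime $p$ there are a number field $F$, an elliptic curve $E/F$ with good ordinary reduction at all primes above $p$, and a false Tate extension $F_\infty/F$ such that $X(E/F_\infty)$ is a torsion $\La(G)$-module that does not belong to $\MH$. Here $G=\Gal(F_\infty/F)$ and $H=\Gal(F_\infty/F^\cyc)$.
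\end{cor}

\begin{proof}
Choose a real quadratic field $K$ in which $p=\fp\fp'$ splits, and an elliptic curve $E_0/\Q$ with good ordinary reduction at $p$. Put $K'=K(E_0[p])$. Let $\mathcal Y/K'$ be the smooth, geometrically connected moduli curve of triples $(E,Q,Q')$, where $(Q,Q')$ is a basis of $E[p]$ with a prescribed Weil pairing. For a prime $v\mid p$ of $K'$, consider the points of $\mathcal Y(K'_v)$ with good ordinary reduction at which the kernel of reduction is generated by $Q$ if $v\mid\fp$, and by $Q'$ if $v\mid\fp'$. This set is open, and $E_0$ shows that it is non-empty.

By a theorem of Moret-Bailly \cite[Th\'eor\`eme 1.3]{MB}, there are a finite extension $F/K'$ in which all these $v$ split completely and a point of $\mathcal Y(F)$ that lies in the prescribed open set at every prime above $p$. The corresponding curve $E/F$ satisfies (a), where $\Si$ is the set of primes above $\fp$. In particular, (\ref{eqn:balanced}) holds. We now apply Theorem \ref{thm:falseTate} and Proposition \ref{prop:large}, with $F_0=F$.
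\end{proof}

\begin{cor}
Let $E$ be an elliptic curve over a number field $F_1$ with good reduction above $p$. Suppose that $E$ has complex multiplication, defined over $F_1$, by the ring of integers of an imaginary quadratic field in which $p$ splits. Assume that $X(E/F_\infty)$ belongs to $\MH$ for every finite extension $F/F_1(E[p])$ and every false Tate extension $F_\infty/F$. Then the Iwasawa $\mu$-invariant of the cyclotomic $\Z_p$-extension of every number field vanishes.
\end{cor}

\begin{proof}
The torsion subgroups for the two primes above $p$ in the field of complex multiplication give a decomposition of $E[p]$ that satisfies (a) and (\ref{eqn:balanced}). For $F_\infty$ as in Theorem \ref{thm:falseTate}, our assumption says that $X(E/F_\infty)$ is finitely generated over $\La(H)$. So $\Sel(E/F_\infty)[p]^H$ is finite. As in the proof of Proposition \ref{prop:large}, the classes in $H^1(F^\cyc,\F_p)$ that are unramified everywhere and trivial above $p$ map to this group with finite kernel. There are thus only finitely many of them, which means that $\mu$ vanishes for $F^\cyc/F$. Every number field is contained in some such $F$, and the vanishing of $\mu$ passes to subfields.
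\end{proof}

\end{document}
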